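\documentclass[12pt, a4paper]{article}

\usepackage{amsmath, amsfonts, amsthm, amssymb}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\ga}{{\mathfrak a}}
\newcommand{\gk}{{\mathfrak k}}
\newcommand{\gl}{{\mathfrak l}}
\newcommand{\gp}{{\mathfrak p}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem*{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}

\title{Modular Forms of Small Weight on Exceptional Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

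\begin{document}

\maketitle

\begin{abstract}
\noindent
The quaternionic real forms of $F_4$, $E_6$, $E_7$ and $E_8$ carry a
theory of modular forms of integral and half-integral weight. We prove
a Serre--Stark theorem in this theory: every modular form of weight
$\frac12$ on a congruence subgroup of the split group $F_4$ is a linear
combination of translates of the theta function of Leslie and Pollack.
For all four groups and all lattices we show that modular forms of
small weight are square integrable, that up to an explicit bound they
can exist in three weights only, and that in these weights they are
singular.
(2020 Mathematics Subject Classification: 11F37, 11F55, 11F70, 22E46)
\end{abstract}

\tableofcontents

\section{Introduction}

Holomorphic modular forms of small weight obey three classical laws. A
non-constant form of small weight on a tube domain can have only one of
finitely many weights, and its Fourier expansion is supported on
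degenerate indices \cite{Re 75}, \cite{Fr 91}. Siegel modular forms of
small weight are square integrable even if they are not cusp forms
(\cite{We 83}; see \cite{Ma 26} for a recent result of this kind on
other domains). Finally, the elliptic modular forms of weight $\frac12$
on congruence subgroups are spanned by unary theta series
\cite{Se-S 77}.

The groups $F_4$ and $E_8$ have no real form of hermitian type. Like
$E_6$ and $E_7$, however, they have a quaternionic real form of rank
four. Starting from the representations studied by Gross and Wallach
\cite{G-W 96} and from the work of Gan, Gross and Savin on $G_2$
\cite{G-G-S 02}, Pollack developed a theory of modular forms on these
groups, with weights, Fourier expansions and constant terms
\cite{Po 20}. Leslie and Pollack extended it to half-integral weights
\cite{L-P 24}. The four groups are indexed by the dimensions
$d=1,2,4,8$ of the real composition algebras, and their nonzero Fourier
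indices have a rank between $1$ and $4$.

Several forms of small weight have been constructed. Gan's automorphic
minimal representations \cite{Ga 00} provide examples, and Pollack
studied forms of weights $4$ and $8$ on $E_8$ \cite{Po 22}. On the
double cover of $F_4$, Loke and Savin constructed a residual
representation \cite{L-S 10}, whose Fourier coefficients were analysed
by Ginzburg \cite{Gi 19}. In it Leslie and Pollack found a modular form
$\Theta$ of weight $\frac12$; its restriction to $G_2$ has Fourier
coefficients which count $2$-torsion in narrow class groups of cubic
fields. These constructions leave two questions open. Which small
weights can occur at all? And are there forms of weight $\frac12$ on
$F_4$ other than those derived from $\Theta$? The second question has
no obvious answer, since on $\SL_2$ the translates of Jacobi's theta
function miss all cusp forms of weight $\frac12$, such as Dedekind's
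$\eta$.

We answer both questions. Every modular form of weight at most
$\frac{3d+2}2$, on any lattice, is square integrable
(Theorem~\ref{thm:L2}). Up to $\frac{3d+1}2$ the only possible weights
are
$$
  \frac d2,\qquad d,\qquad \frac{3d+1}2
$$
(Theorem~\ref{thm:vanishing}), and in these weights all Fourier
coefficients of rank greater than $1$, $2$ and $3$, respectively, vanish
(Theorem~\ref{thm:singular}). The main result is
Theorem~\ref{thm:main}: the forms of weight $\frac12$ on all congruence
subgroups of the split group $F_4$ over $\Q$ make up a single
irreducible module, generated by $\Theta$. In particular there are no
cusp forms, and there is no analogue of $\eta$.

The closest earlier results known to us are the rigidity and
multiplicity one theorems for minimal representations of several linear
groups, due to Gan and Savin \cite{G-S 05} and to Kobayashi and Savin
\cite{K-S 15}. There a local component is assumed to be the irreducible
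minimal representation. A modular form, in contrast, is only required
to satisfy a differential equation of first order, and the module
defined by this equation is reducible in the weights at hand. We remove
this difficulty by proving square integrability first, as Weissauer did
for Siegel modular forms. For Theorem~\ref{thm:main} we then pass to
elliptic modular forms of weight $\frac12$ by taking constant terms, and
write these as theta series. The decisive point is that the odd local
Weil representations, which are responsible for $\eta$, cannot occur.
We do not classify the forms in the other singular weights, and we do
not prove the converse of Theorem~\ref{thm:singular}.

The article is arranged as follows. Section~\ref{sec:notation} lists
the notation and some standard facts about the four groups.
Section~\ref{sec:forms} introduces modular forms and proves their square
integrability. Section~\ref{sec:singular} treats the singular weights,
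and section~\ref{sec:half} the weight $\frac12$ on $F_4$. The proofs of
four lemmas of a more technical kind are collected in
section~\ref{sec:proofs}.

\section{Notation}
\label{sec:notation}

Groups and Lie algebras act on functions by right translation. For the
structure theory quoted below see \cite{G-W 96} and \cite{L-M 01}.

\begin{list}{}{\labelwidth=45pt \leftmargin=55pt}
\item[$G$, $d$]
The simply connected Lie group with Lie algebra
$\mathfrak f_{4(4)}$, $\mathfrak e_{6(2)}$, $\mathfrak e_{7(-5)}$ or
$\mathfrak e_{8(-24)}$, and accordingly $d=1,2,4,8$. Its centre is
finite.
\item[$K$]
A maximal compact subgroup. One has $K=\SU(2)\times L$, where $L$ is of
type $C_3$, $A_5$, $D_6$ or $E_7$.
\item[$\g$]
The complexified Lie algebra of $G$, with Cartan decomposition
$\g=\gk\oplus\gp$ and enveloping algebra $\mathcal U(\g)$. The invariant
form $\langle\ ,\ \rangle$ is normalized so that long roots have square
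length $2$. The Casimir element acts on $\g$ by $6d+12$.
\item[$V_m$]
The $m$th symmetric power of $\C^2$, on which $K$ acts through $\SU(2)$.
\item[$W$]
The self-dual $L$-module of dimension $6d+8$ with $\gp=V_1\otimes W$. Let
$\omega$ be its highest weight, and $\xi$ that of the adjoint
representation $\gl$ of $L$. Writing $W_\lambda$ for the irreducible
module of highest weight $\lambda$, one has
$$
  S^2W=W_{2\omega}\oplus\gl,\qquad
  S^3W=W_{3\omega}\oplus W_{\omega+\xi}\oplus W,
$$
and $S^4W$ contains the trivial module $\C$.
\item[$O_j$]
The four nonzero orbits $O_1,\dots,O_4$ of $L_\C\times\C^\times$ in $W$,
of strictly increasing dimension. The elements of $O_j$ have
{\it rank} $j$. The zero sets of $\gl\subset S^2W$, $W\subset S^3W$ and
$\C\subset S^4W$ consist of the elements of rank at most $1$, $2$ and
$3$.
\item[$\ga$]
A maximal abelian subspace of the real form of $\gp$. The restricted
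roots form a system of type $F_4$. The long roots $\pm e_i\pm e_j$ have
multiplicity $1$, the short ones multiplicity $d$.
\item[$\alpha_i$]
The simple roots $\alpha_1=e_2-e_3$, $\alpha_2=e_3-e_4$, $\alpha_3=e_4$,
$\alpha_4=\frac12(e_1-e_2-e_3-e_4)$.
\item[$\beta$]
The highest root
$e_1+e_2=2\alpha_1+3\alpha_2+4\alpha_3+2\alpha_4$. Its coroot defines the
{\it Heisenberg grading} $\g=\g_{-2}\oplus\dots\oplus\g_2$. Here
$\dim\g_{\pm2}=1$, and $\g_{\pm1}$ is isomorphic to $W$ as a
prehomogeneous space.
\item[$\rho$]
Half the sum of the positive roots, with multiplicities:
$$
  \rho=(3d+5)\alpha_1+(6d+9)\alpha_2+(9d+12)\alpha_3+(5d+6)\alpha_4 .
$$
\item[$E_\gamma$, $K_\gamma$]
For a root $\gamma$ of multiplicity $1$, real root vectors such that
$E_\gamma,\gamma^\vee,E_{-\gamma}$ is an $\mathfrak{sl}_2$-triple and
$K_\gamma=E_\gamma-E_{-\gamma}$ lies in $\gk$.
\item[$\A$, $\psi$]
The adeles $\A=\R\times\A_f$ of $\Q$, and the character of $\A/\Q$ with
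$\psi(x)=e^{2\pi ix}$ for real $x$.
\end{list}

\section{Modular Forms on Quaternionic Groups}
\label{sec:forms}

For $m\ge1$ one has
$\gp\otimes V_m=(V_{m+1}\otimes W)\oplus(V_{m-1}\otimes W)$. The
definition used in \cite{Po 20} and \cite{L-P 24} can be phrased as
follows.

\begin{Definition}
Let $\Gamma$ be a lattice in $G$ and $m\ge1$. A {\sl modular form of
weight $\frac m2$ on $\Gamma$} is a $K$-equivariant linear map
$F:v\mapsto F_v$ from $V_m$ to the smooth functions of moderate growth on
$\Gamma\backslash G$ such that
\begin{equation}
\label{eq:schmid}
  \text{the map } X\otimes v\mapsto XF_v \text{ vanishes on }
  V_{m-1}\otimes W\subset\gp\otimes V_m .
\end{equation}
\end{Definition}

Since $G$ is simply connected, this includes forms on the linear
quotients of $G$. Passing to a smaller lattice, it also includes forms
with a multiplier system of finite order.

Let $\widetilde\Pi_m$ be the quotient of
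$\mathcal U(\g)\otimes_{\mathcal U(\gk)}V_m$ by the submodule generated by
$V_{m-1}\otimes W$. The $(\g,K)$-module generated by a modular form of
weight $\frac m2$ is a quotient of $\widetilde\Pi_m$.

\begin{Lemma}
\label{lem:universal}
The graded module $\gr\widetilde\Pi_m$ is a quotient of
$\bigoplus_{n\ge0}V_{m+n}\otimes S^nW$, on which $\gp=V_1\otimes W$ acts by
multiplication in both factors. In particular, $\widetilde\Pi_m$ is
admissible, the centre of $\mathcal U(\g)$ acts on it by scalars, and it
has at most one irreducible quotient.
\end{Lemma}

\begin{proof}
The graded module is a quotient of $S(\gp)\otimes V_m$ in which
$(u\otimes w)\otimes u'v=(u'\otimes w)\otimes uv$ for $u,u'\in V_1$,
$w\in W$ and $v\in V_{m-1}$. These relations allow us to permute all
$m+n$ factors from $V_1$ in a monomial of degree $n$, which proves the
first claim. The others follow, since the generating $K$-type $V_m$
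occurs at most once.
\end{proof}

We denote the irreducible quotient by $\Pi_m$. Condition
\eqref{eq:schmid} controls the derivative of a form in every direction
of $\ga$. The following lemma is proved in section~\ref{sec:proofs}.

\begin{Lemma}
\label{lem:radial}
Let $f:V_m\rightarrow C^\infty(G)$ be $K$-equivariant and satisfy
\eqref{eq:schmid}. Then, for $X\in\ga$ and $v\in V_m$,
\begin{equation}
\label{eq:radial}
  Xf_v=f_{\Lambda(X)v}
  +\frac2m\sum_{\gamma>0\text{ long}}\gamma(X)\,E_\gamma f_{K_\gamma v}.
\end{equation}
Here the endomorphisms $\Lambda(X)$ of $V_m$ are simultaneously
diagonalizable, with eigenvalues
$$
  \frac{m+2}2\,\beta(X)-\frac{j^2}{2m}\,\alpha_1(X)
  \qquad(j=-m,-m+2,\dots,m).
$$
For long $\gamma$ the element $K_\gamma$ has the eigenvalues $\pm\frac i2$
on $V_1$. If $d=1$ and $\gamma$ is short, then $K_\gamma$ acts on $V_1$
as $0$.
\end{Lemma}

\begin{Theorem}
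\label{thm:L2}
Let $1\le m\le 3d+2$. Then every modular form of weight $\frac m2$, on
any lattice $\Gamma$, is square integrable. If it is nonzero, it
generates the irreducible module $\Pi_m$, and $\Pi_m$ is unitary.
\end{Theorem}

\begin{proof}
By Lemma~\ref{lem:universal} the $F_v$ are automorphic forms. The lattice
is arithmetic by Margulis' theorem, so that Langlands' criterion applies
(\cite[\S5]{La 76}, \cite[I.4.11]{M-W 95}). It says that an automorphic
form is square integrable if, for every proper rational parabolic
subgroup $P=MAN$, all exponents $\lambda$ of its constant term along $P$
satisfy $\operatorname{Re}\lambda(X)<\rho(X)$ for the nonzero $X$ in the
closed positive chamber of the Lie algebra of $A$.

Conjugating $\ga$ by an element of $K$ we may assume that $P$ is
standard. The constant term $f$ of $F$ along $P$ satisfies
\eqref{eq:schmid}. Let $X$ be in the Lie algebra of $A$. If $\gamma>0$ and
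$\gamma(X)\neq0$, then $E_\gamma$ lies in the Lie algebra of $N$, so that
$E_\gamma f_v$ vanishes on $P$. Hence \eqref{eq:radial} gives
$$
  f_v\big(\exp(X)x\big)=f_{\exp(\Lambda(X))v}(x)\qquad(x\in MA).
$$
Since $G=PK$, the exponents are among the eigenvalues of $\Lambda$. On the
closed positive chamber these are at most $\frac{3d+4}2\beta$. The
criterion is therefore satisfied, because
$$
  \rho-\tfrac{3d+4}2\beta
  =\alpha_1+\big(\tfrac32d+3\big)\alpha_2+(3d+4)\alpha_3+(2d+2)\alpha_4 .
$$

A square integrable automorphic form generates a unitary, hence
semisimple, $(\g,K)$-module. A nonzero semisimple quotient of
$\widetilde\Pi_m$ is generated by a $K$-type of multiplicity one, and is
therefore irreducible.
\end{proof}

\begin{Remark}
For the Heisenberg parabolic subgroup the exponent $\frac{m+2}2\beta$ is
visible in Pollack's formula for the constant term \cite{Po 20}.
\end{Remark}

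\section{Singular Weights}
\label{sec:singular}

The reducibility and unitarity of the modules in question were analysed
by Gross and Wallach. We quote only the following existence statement
\cite[\S5]{G-W 96}, and derive the rest of what we need: for every
$m\ge1$ there is a $(\g,K)$-module $\pi_m$ which has an infinitesimal
character and whose restriction to $K$ is
$\bigoplus_{n\ge0}V_{m+n}\otimes S^nW$.

For an irreducible $L$-module $E$ let $C(E)$ be the eigenvalue of the
Casimir element of $\gl$, and set
$$
  \kappa(r,E)=C(E)+\tfrac12(r+2)(r-6d-8).
$$
We call a $K$-submodule $V_r\otimes E$ of a $(\g,K)$-module {\it lowest}
if its image under $\gp$ has no component of $\SU(2)$-type $V_{r-1}$. The
next lemma, an inequality of Parthasarathy's type, is proved in
section~\ref{sec:proofs}.

\begin{Lemma}
\label{lem:casimir}
Let $V_r\otimes E$, with $r\ge1$, be a $K$-submodule of a $(\g,K)$-module
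on which the Casimir element acts by a scalar $\kappa$. If it is lowest,
then $\kappa=\kappa(r,E)$. If the module is unitary, then
$\kappa\le\kappa(r,E)$, with equality only if $V_r\otimes E$ is lowest.
\end{Lemma}

The $K$-type $V_m$ is lowest in $\pi_m$ and in $\Pi_m$. Hence the Casimir
element acts on both by $\kappa(m,\C)$, and $\Pi_m$ is the irreducible
subquotient of $\pi_m$ which contains $V_m$. For $E\subset S^nW$ put
$$
  \delta(n,E)=\kappa(m+n,E)-\kappa(m,\C)=C(E)+n(m-3d-3)+\tfrac12n^2 .
$$
In all four cases $C(W)=3d+\frac92$, $C(\gl)=4d+4$,
$\langle\omega,\omega\rangle=\frac32$ and $\langle\omega,\xi\rangle=1$.
This gives the following table, which is complete for $1\le n\le3$.
$$
\begin{array}{c|c|c|c}
n&E&C(E)&\delta(n,E)\\ \hline
1&W&3d+9/2&m+2\\
2&W_{2\omega}&6d+12&2m+8\\
2&\gl&4d+4&2(m-d)\\
3&W_{3\omega}&9d+45/2&3m+18\\
3&W_{\omega+\xi}&7d+21/2&3m-2d+6\\
3&W&3d+9/2&3(m-2d)\\
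4&\C&0&4(m-3d-1)
\end{array}
$$

\begin{Theorem}
\label{thm:vanishing}
Let $1\le m\le3d$ and $m\neq d,2d$. Then there is no nonzero modular form
of weight $\frac m2$ on any lattice in $G$.
\end{Theorem}

\begin{proof}
Let $(n,E)$ be $(2,\gl)$, $(3,W)$ or $(4,\C)$, according as $m<d$,
$d<m<2d$ or $2d<m\le3d$. Then $\delta(n,E)<0$, whereas $\delta$ is
positive in the degrees $1,\dots,n-1$.

Take an irreducible subquotient of $\pi_m$ containing $V_{m+n}\otimes E$,
and let $V_{m+n'}$ be its smallest $\SU(2)$-type. All its $K$-types in
degree $n'$ are lowest, so that $\delta$ vanishes on them by
Lemma~\ref{lem:casimir}. This excludes $1\le n'\le n$. Hence $n'=0$, and
$V_{m+n}\otimes E$ occurs in $\Pi_m$. By Lemma~\ref{lem:casimir} the
module $\Pi_m$ is then not unitary, and Theorem~\ref{thm:L2} proves the
claim.
\end{proof}

\begin{Corollary}
There is no nonzero modular form of weight $\frac32$ on $F_4$. On $E_8$
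there is none of integral or half-integral weight at most $12$, except
in the weights $4$ and $8$.
\end{Corollary}

To pass from $K$-types to Fourier coefficients we use the following
result of Matumoto \cite{Mt 87}, with its short proof. We identify $\g$
with its dual by means of $\langle\ ,\ \rangle$.

\begin{Lemma}
\label{lem:matumoto}
Let $\g=\bigoplus\g_i$ be a $\Z$-grading and $e\in\g_{-1}$. Suppose that a
$\g$-module annihilated by a two-sided ideal $\mathcal J$ of
$\mathcal U(\g)$ has a linear form $\lambda\neq0$ with
$\lambda(Xy)=\langle e,X\rangle\lambda(y)$ for all $y$ and all
$X\in\g_{\ge1}$. Then $e$ lies in the zero set of $\gr\mathcal J$.
\end{Lemma}

\begin{proof}
Otherwise there is a polynomial $P$ in $\gr\mathcal J$ with $P(e)\neq0$
which is homogeneous of some degree $n$ and also homogeneous for the
grading. Its weight for the grading is then $n$. Lift $P$ to an element
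$u\in\mathcal J$ of degree $n$ and weight $n$, and write $u$ in a
Poincar\'e--Birkhoff--Witt basis with the factors from $\g_{\ge2}$ on the
left. A monomial with such a factor is killed by $\lambda$. Every other
monomial is a product of $n$ elements of $\g_1$. Thus
$0=\lambda(uy)=P(e)\lambda(y)$ for all $y$, a contradiction.
\end{proof}

Let $N$ be the unipotent subgroup of $G$ belonging to $\g_1\oplus\g_2$ for
a $G$-conjugate of the Heisenberg grading, and assume that
$\Gamma\cap N$ is a lattice in $N$. The Fourier coefficients of $F$ are
the functions
$$
  g\mapsto\int_{(\Gamma\cap N)\backslash N}F_v(ng)\,\chi(n)^{-1}\,dn ,
$$
where $\chi$ is a unitary character of $N$ trivial on $\Gamma\cap N$. The
differential of $\chi$ is an element of $\g_{-1}\cong W$, whose rank we
call the rank of the coefficient.

\begin{Theorem}
\label{thm:singular}
Let $(m,j)$ be one of the pairs $(d,1)$, $(2d,2)$, $(3d+1,3)$. Then all
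Fourier coefficients of rank greater than $j$ of a modular form of
weight $\frac m2$ vanish.
\end{Theorem}

\begin{proof}
We may assume that the form is nonzero, so that it generates the unitary
module $\Pi_m$. Let $(n,E)$ be $(2,\gl)$, $(3,W)$ or $(4,\C)$,
respectively; then $\delta(n,E)=0$. A copy of $V_{m+n}\otimes E$ in
$\Pi_m$ would be lowest by Lemma~\ref{lem:casimir}. It would therefore be
orthogonal to the image under $\gp$ of the $V_{m+n-1}$-isotypic part. By
Lemma~\ref{lem:universal} this image projects onto the
$V_{m+n}$-isotypic part. So there is no such copy.

Hence $\gr\Pi_m$ is a quotient of
$\bigoplus_\nu V_{m+\nu}\otimes(S(W)/I)_\nu$, where $I$ is the ideal
generated by $E\subset S^nW$. The Gelfand--Kirillov dimension of $\Pi_m$
is thus at most $\dim O_j+1$. Let $\mathcal J$ be the annihilator of
$\Pi_m$ and $\mathcal V$ the zero set of $\gr\mathcal J$. By Gabber's
inequality \cite[Ch.~9]{K-L 00}, $\dim\mathcal V$ is at most twice the
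Gelfand--Kirillov dimension, whence
\begin{equation}
\label{eq:variety}
  \dim\mathcal V\le2\dim O_j+2 .
\end{equation}

Let $e\in\g_{-1}$ have rank $i\ge1$. The alternating form
$\langle e,[X,Y]\rangle$ pairs $\g_0$ with $\g_1$, with rank $\dim O_i$,
and $\g_{-1}$ with $\g_2$, with rank $1$. So the adjoint orbit of $e$ has
dimension $2\dim O_i+2$. The ideal $\mathcal J$ is stable under $\Ad G$,
and so annihilates the module generated by all translates of the $F_v$.
If the Fourier coefficient attached to $e$ is nonzero,
Lemma~\ref{lem:matumoto} shows that $\mathcal V$ contains $e$, and hence
its orbit. Now \eqref{eq:variety} gives $i\le j$.
\end{proof}

\begin{Remark}
The variety $\mathcal V$ consists of nilpotent elements, since $\Pi_m$ has
an infinitesimal character. For $m=d$ the right hand side of
\eqref{eq:variety} is the dimension of the minimal nilpotent orbit, the
orbit of the long root vectors. Hence in this case every nonzero element
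of $\mathcal V$ lies in that orbit.
\end{Remark}

\section{Modular Forms of Weight $\frac12$ on $F_4$}
\label{sec:half}

From now on $d=m=1$. Let $\bG$ be the Chevalley group of type $F_4$, with
torus $T$, maximal unipotent subgroup $U$ and root subgroups
$U_\gamma=\{x_\gamma(t)\}$. We choose $K$, $\ga$ and the $E_\gamma$ so that
$x_\gamma(t)=\exp(tE_\gamma)$. Let $G_\A$ be the metaplectic double cover
of $\bG(\A)$. The inverse image of $\bG(\R)$ is $G$, and we write $G_f$
for that of $\bG(\A_f)$. We use the following standard facts
(see~\cite{L-S 10}).
\begin{enumerate}
\item[(i)]
The groups $\bG(\Q)$ and $\bG(\Z_p)$, for odd $p$, lift to $G_\A$, and
adelic unipotent subgroups lift canonically. Elements supported at
different places commute.
\item[(ii)]
Let $S_\gamma(\A)\subset G_\A$ be the closed subgroup generated by the
$x_{\pm\gamma}(t)$. It is the metaplectic cover of $\SL_2(\A)$ if $\gamma$
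is long, and $\SL_2(\A)$ if $\gamma$ is short.
\item[(iii)]
Let $h_i(a)$ be Steinberg's lift of $\alpha_i^\vee(a)$. The commutator of
$h_1(a)$ and $h_2(b)$ is the Hilbert symbol $(a,b)$. For
$\{i,j\}\neq\{1,2\}$ the elements $h_i(a)$ and $h_j(b)$ commute.
\end{enumerate}

Let $M_{\frac12}$ be the space of all $K$-equivariant maps $F$ from $V_1$
to the smooth functions of moderate growth on $\bG(\Q)\backslash G_\A$
which satisfy \eqref{eq:schmid} and are fixed by an open subgroup of
$G_f$. By strong approximation this is the space of modular forms of
weight $\frac12$ on all congruence subgroups. The $F_v$ are genuine,
i.e.~the kernel of the covering acts on them nontrivially, because it
does so on $V_1$. The $G_f$-module $M_{\frac12}$ is admissible by
Harish-Chandra's finiteness theorem, and unitary by
Theorem~\ref{thm:L2}. Hence it is semisimple.

For a unipotent $\Q$-subgroup $Y$ and a character $\chi$ of $Y(\A)$
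trivial on $Y(\Q)$ we put
$$
  \varphi_{Y,\chi}(g)=\int_{Y(\Q)\backslash Y(\A)}\varphi(yg)\,\chi(y)^{-1}\,dy ,
$$
and we omit $\chi$ if it is trivial. The {\it constant term} $c_F$ of
$F$ is the function from $G_f$ to the dual of $V_1$ given by
$c_F(g)(v)=(F_v)_U(g)$.

The form $\Theta$ of Leslie and Pollack \cite{L-P 24} is a nonzero
element of $M_{\frac12}$. It belongs to the representation which is
obtained in \cite{L-S 10} as a residue of Eisenstein series on the Borel
subgroup, and so $c_\Theta\neq0$. We need nothing else about $\Theta$.

\begin{Theorem}
\label{thm:main}
A form in $M_{\frac12}$ whose constant term vanishes is zero. The
$G_f$-module $M_{\frac12}$ is irreducible. Thus every modular form of
weight $\frac12$ on a congruence subgroup of $F_4$ is a finite linear
combination of translates of $\Theta$.
\end{Theorem}

\begin{Corollary}
There are no nonzero cusp forms in $M_{\frac12}$. The representation of
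Loke and Savin is the only irreducible space of automorphic forms on
$G_\A$ with archimedean component $\Pi_1$.
\end{Corollary}

We prepare the proof by attaching elliptic modular forms to $F$. For
$m=1$ the operator $\Lambda$ of Lemma~\ref{lem:radial} is the scalar
$$
  \mu=\tfrac12(3\beta-\alpha_1),\qquad\text{with}\quad
  \mu(\alpha_1^\vee)=\mu(\alpha_2^\vee)=\tfrac12,\quad
  \mu(\alpha_3^\vee)=\mu(\alpha_4^\vee)=0 .
$$
Let $\alpha$ be a simple root, let $U^\alpha$ be generated by the other
positive root subgroups, and put $f_v=(F_v)_{U^\alpha}$. On
$S_\alpha(\R)\exp(\ga)G_f$ all terms with $\gamma\neq\alpha$ in
\eqref{eq:radial} vanish. In particular, the kernel of $\alpha$ in $\ga$
acts there by $\mu$. By the Iwasawa decomposition $f$ is therefore
determined by its values on $S_\alpha(\R)G_f$. In the same way
$(F_v)_U$ transforms under $\exp(\ga)$ by $e^\mu$ and is determined
by~$c_F$.

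If $\alpha$ is short and $g\in G_f$, the function $s\mapsto f_v(sg)$ on
$S_\alpha(\A)$ is killed by $\alpha^\vee$ and by $K_\alpha$. It is thus
invariant under $S_\alpha(\R)$, and constant by strong approximation.
Hence
\begin{equation}
\label{eq:short}
  c_F\big(h_i(a)g\big)=c_F(g)\qquad(i=3,4,\ a\in\A_f^\times).
\end{equation}

If $\alpha$ is long, fix $v\neq0$ with $K_\alpha v=\frac i2v$. Then
\eqref{eq:radial} reads
$$
  \alpha^\vee f_v=\tfrac12f_v+2i\,E_\alpha f_v
$$
on $S_\alpha(\A)$. In the usual coordinates $z=x+iy$ one has
$\alpha^\vee=2y\partial_y$ and $E_\alpha=y\partial_x$, so that this is the
Cauchy--Riemann equation for $y^{-1/4}f_v$. Since $f_v$ has moderate
growth, its restriction to $S_\alpha(\A)$ is the adelic lift of an
elliptic modular form $j_\alpha(F)$ of weight $\frac12$ on a congruence
subgroup. The map $j_\alpha$ is $S_\alpha(\A_f)$-equivariant, and the
constant Fourier coefficient of $j_\alpha(gF)$ is $c_F(g)(v)$.

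Write an element of $T(\Q)$ as $\tau=\tau_\infty\tau_f$ with
$\tau_\infty\in G$ and $\tau_f\in G_f$. Then
$f(s\tau_fg)=f(\tau_\infty^{-1}sg)$ for $s\in S_\alpha(\R)$ and
$g\in G_f$. We note three consequences.
\begin{enumerate}
\item[(a)]
If $\tau_\infty=\exp(X)k$ with $X\in\ga$ and $k\in K$, then
$c_F(\tau_fg)(w)=e^{-\mu(X)}c_F(g)(k^{-1}w)$ for all $w\in V_1$.
\item[(b)]
For a submodule $M'$ of $M_{\frac12}$ the space $j_\alpha(M')$ is stable
under the substitutions $z\mapsto z/t$ with $t\in\Q_{>0}$. Indeed, take
$\tau$ with $\tau_\infty\in\exp(\ga)$ and $\alpha(\tau)=t$.
\item[(c)]
If $j_\alpha(M')=0$, then $f=0$ for all $F\in M'$. Likewise, if
$c_F(g)(v)=0$ for all $g$, then $c_F=0$. Indeed, take $\tau$ of order
two with $\alpha(\tau)=-1$. Then $\tau_\infty$ lies in $K$ and
interchanges the two eigenlines of $K_\alpha$ in $V_1$.
\end{enumerate}

We use the theorem of Serre and Stark \cite{Se-S 77} in the following
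form. Every elliptic modular form of weight $\frac12$ on a congruence
subgroup is, in a unique way, a finite sum
\begin{equation}
\label{eq:serre-stark}
  \sum_{t}\ \sum_{x\in\Q}\Phi_t(x)\,e^{2\pi itx^2z},
\end{equation}
where $t$ runs through the squarefree positive integers and the $\Phi_t$
are even, locally constant functions of compact support on $\A_f$. The
metaplectic group of $\A_f$ acts on each $\Phi_t$ by a Weil
representation. Thus $x_\alpha(b)$ multiplies $\Phi_t$ by $\psi(tbx^2)$,
the Weyl element acts by a Fourier transform, and, for
$\alpha=\alpha_i$, the element $h_i(a)$ sends $\Phi_t(x)$ to
$$
  \nu(a)\,(t,a)\,|a|^{1/2}\,\Phi_t(ax),
$$
where $\nu(a)$ is a root of unity independent of $t$. The element
$h_i(a)^2$ therefore multiplies the constant coefficient of every form
by the same scalar. It commutes with all $\tau_f$ by (iii), so that (a),
applied to the element $\tau$ used in (c), yields
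\begin{equation}
\label{eq:long}
  c_F\big(h_i(a)^2g\big)=\nu(a)^2|a|\,c_F(g)\qquad(i=1,2,\ a\in\A_f^\times).
\end{equation}

Finally, let $\mathcal A$ be the space spanned by all $G_\A$-translates
of the functions $F_v$, for $F\in M_{\frac12}$ and $v\in V_1$, and by
their derivatives. It is annihilated by the annihilator $\mathcal J$ of
$\Pi_1$. Let $\psi_1$ be the character of $U(\A)$ which sends
$x_{\alpha_1}(t)$ to $\psi(t)$ and is trivial on the other root
subgroups. For a prime $p$ let $\epsilon_p$ be the idele which is $-1$ at
$p$ and $1$ elsewhere. The following two lemmas are proved in
section~\ref{sec:proofs}.

\begin{Lemma}
\label{lem:detect}
If $\varphi\in\mathcal A$ and $\varphi_{U,\psi_1}$ vanishes identically,
then $\varphi=0$.
\end{Lemma}

\begin{Lemma}
\label{lem:parity}
For every prime $p$ there is a constant $c_p$ such that
$\varphi_{U,\psi_1}\big(h_1(\epsilon_p)\big)=c_p\,\varphi_{U,\psi_1}(1)$
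for all $\varphi\in\mathcal A$.
\end{Lemma}

The point of Lemma~\ref{lem:parity} is that one constant serves for all
of $\mathcal A$, and not merely for each irreducible constituent.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M^0$ be the submodule of all $F$ with $c_F=0$, and let
$j=j_{\alpha_1}$. Denote by $\mathcal S$ the space of the functions
$\Phi_1$ which occur in the expansions \eqref{eq:serre-stark} of the
forms in $j(M_{\frac12})$, and by $\mathcal S^0$ the corresponding space
for $j(M^0)$. Both are stable under the Weil representation.

We first show that the functions in $\mathcal S$ are even at every prime
separately. Up to a fixed nonzero factor, $(F_v)_{U,\psi_1}(1)$ is the
coefficient of $e^{2\pi iz}$ in $j(F)$, which is $2\Phi_1(1)$. By
Lemma~\ref{lem:parity} there is a constant $c_p'$ with
$\Phi(\epsilon_p)=c_p'\Phi(1)$ for all $\Phi\in\mathcal S$. Apply this to
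$h_1(a)\Phi$. Since $\A_f^\times$ is dense in $\A_f$, we obtain
$$
  \Phi(\epsilon_px)=c_p'\,\Phi(x)\qquad(\Phi\in\mathcal S,\ x\in\A_f).
$$
By (c) the image under $j$ of some translate of $\Theta$ has a nonzero
constant coefficient. For this form $\Phi_t(0)\neq0$ for some $t$, and by
(b) there is a $\Phi\in\mathcal S$ with $\Phi(0)\neq0$. Hence $c_p'=1$ for
all $p$. So every $\Phi\in\mathcal S$ is a function of $x^2$.

Let $F\in M^0$. The constant coefficient of $j(h_1(a)F)$ vanishes, so
that $\sum_t(t,a)\Phi_t(0)=0$ for all $a\in\A_f^\times$. The characters
$a\mapsto(t,a)$ are distinct, whence $\Phi_1(0)=0$. Thus all functions in
$\mathcal S^0$ vanish at $0$. Applying $x_{\alpha_1}(b)$ and then the Weyl
element we find
$$
  \int_{\A_f}\Phi(x)\,\psi(bx^2)\,dx=0
  \qquad(\Phi\in\mathcal S^0,\ b\in\A_f).
$$
So the image of the measure $\Phi(x)\,dx$ under $x\mapsto x^2$ is zero.
Since $\overline\Phi$ is a function of $x^2$, this gives
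$\int|\Phi|^2=0$. We conclude that $\mathcal S^0=0$, and by (b) that
$j(M^0)=0$. By (c) the constant terms along $U^{\alpha_1}$ of the forms
in $M^0$ vanish, and with them their coefficients for $(U,\psi_1)$.
Lemma~\ref{lem:detect} now gives $M^0=0$, which is the first claim.

For the second claim let $\Sigma$ be a set of $s$ primes containing $2$,
and let $M^\Sigma$ be the space of forms fixed by
$\prod_{p\notin\Sigma}\bG(\Z_p)$. These spaces exhaust $M_{\frac12}$. Write
$G_\Sigma$ and $T_\Sigma$ for the inverse images of $\bG(\Q_\Sigma)$ and
$T(\Q_\Sigma)$, where $\Q_\Sigma=\prod_{p\in\Sigma}\Q_p$. It suffices to
show that $M^\Sigma$ is irreducible under $G_\Sigma$ whenever it is
nonzero.

A form $F\in M^\Sigma$ is determined by the restriction of $c_F$ to
$G_\Sigma$. This follows from the first claim, the Iwasawa decomposition
outside $\Sigma$, the equality
$T(\A_f)=T(\Q)T(\Q_\Sigma)\prod_{p\notin\Sigma}T(\Z_p)$, and (a). Let $I$
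be the $T_\Sigma$-module of the restrictions of these $c_F$ to
$T_\Sigma$. Then $M^\Sigma$ embeds into the module $\operatorname{Ind}I$
obtained from $I$ by unnormalized induction from the Borel subgroup to
$G_\Sigma$.

Let $Z_\Sigma$ be the central subgroup of $T_\Sigma$ generated by the
kernel of the covering and the elements $h_1(a)^2$, $h_2(a)^2$, $h_3(a)$,
$h_4(a)$. By \eqref{eq:short} and \eqref{eq:long} it acts on $I$ by a
character whose absolute value is given by $\mu$. The quotient
$T_\Sigma/Z_\Sigma$ is $D\times D$, where
$D=\Q_\Sigma^\times/\Q_\Sigma^{\times2}$ has order $2^{2s+1}$. The image in
$D$ of the $\Sigma$-units of $\Q$ has order $2^{s+1}$. By (a), a function
in $I$ is therefore determined by its values at $2^{2s}$ points, and
these values lie in a space of dimension two. Thus
$\dim I\le2^{2s+1}$. On the other hand, the commutator pairing on
$D\times D$ is non-degenerate by (iii), so that every nonzero genuine
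representation of $T_\Sigma$ has dimension at least $|D|=2^{2s+1}$. Hence
$I$ is irreducible.

By the geometric lemma (\cite[Theorem~5.2]{B-Z 77}; see
\cite[\S I.2]{K-P 84} for its use on covering groups) the Jacquet module
of $\operatorname{Ind}I$ has a filtration whose quotients are the Weyl
twists of $I$. Their exponents at the primes of $\Sigma$ are
$\rho+w(\mu-\rho)$, with one element $w$ of the Weyl group for each prime.
The weight $\rho-\mu$ is regular, since its values on the simple coroots
are $\frac12,\frac12,1,1$. So $I$ occurs exactly once in the Jacquet
module. But evaluation at $1$ maps the Jacquet module of every nonzero
submodule of $\operatorname{Ind}I$ onto $I$. As the Jacquet functor is
exact, $\operatorname{Ind}I$ contains no direct sum of two nonzero
submodules. The module $M^\Sigma$ is unitary and admissible, hence
semisimple, and so it is irreducible.
\end{proof}

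\section{Proofs}
\label{sec:proofs}

It remains to prove Lemmas~\ref{lem:radial}, \ref{lem:casimir},
\ref{lem:detect} and~\ref{lem:parity}. In the first two, $d$ and $m$ are
again arbitrary.

We begin by locating the ideal $\mathfrak{su}(2)$ of the Lie algebra of
$K$. The positive long restricted roots fall into three sets of four
orthogonal roots,
\begin{gather*}
  \Delta_1=\{e_1\pm e_2,\ e_3\pm e_4\},\qquad
  \Delta_2=\{e_1\pm e_3,\ e_2\pm e_4\},\\
  \Delta_3=\{e_1\pm e_4,\ e_2\pm e_3\}.
\end{gather*}
We claim that, after changing the signs of some of the pairs
$E_{\pm\gamma}$, the elements
\begin{equation}
\label{eq:J}
  J_a=\tfrac12\sum_{\gamma\in\Delta_a}K_\gamma\qquad(a=1,2,3)
\end{equation}
form an orthogonal basis of $\mathfrak{su}(2)$, and that each has the
eigenvalues $\pm i$ on $V_1$.

Indeed, with respect to a compact Cartan subalgebra, $\mathfrak{su}(2)$
belongs to a long root $\beta_c$, and the noncompact roots are those
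having scalar product $\pm1$ with $\beta_c$. In a subsystem of long roots
of type $D_4$ through $\beta_c$ we can write
$2\beta_c=\gamma_1+\dots+\gamma_4$ with orthogonal long roots $\gamma_l$.
These are noncompact and strongly orthogonal. They give four commuting
copies of $\mathfrak{sl}_2(\R)$, whose intersections with $\gp$ span a
$K$-conjugate of $\ga$. We may take it to be $\ga$. The Cayley transforms
of the $\gamma_l$ are then four orthogonal long restricted roots, and
$i\beta_c^\vee=\frac12\sum_l i\gamma_l^\vee$ has the form \eqref{eq:J} for
one index $a$. The normalizer of $\ga$ in $K$ preserves
$\mathfrak{su}(2)$ and permutes the three sets $\pm\Delta_a$ transitively.
This gives the other two elements. They are orthogonal since the
$\Delta_a$ are disjoint.

It follows that $J_1^2+J_2^2+J_3^2$ acts on $V_r$ by $-r(r+2)$. Hence the
operator
$$
  B=r+\sum_a\ad J_a\otimes J_a
$$
on $\gp\otimes V_r$ is $0$ on $V_{r+1}\otimes W$ and $2r+2$ on
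$V_{r-1}\otimes W$.

\begin{proof}[Proof of Lemma~\ref{lem:radial}]
The statement does not depend on the signs of the $E_{\pm\gamma}$, so we
may use \eqref{eq:J}. The element $K_\gamma$ acts on $V_m$ through its
orthogonal projection to $\mathfrak{su}(2)$. This projection is
$\frac12J_a$ for $\gamma\in\Delta_a$, and $0$ for short $\gamma$. This
proves the last two assertions.

Condition \eqref{eq:schmid}, applied to $B(X\otimes v)$, says
$$
  m\,Xf_v+\sum_a[J_a,X]\,f_{J_av}=0 .
$$
For $X\in\ga$ one has $[K_\gamma,X]=\gamma(X)(K_\gamma-2E_\gamma)$. With
$q_a=\frac14\sum_{\gamma\in\Delta_a}\gamma$ we obtain
$$
  m\,Xf_v=-\sum_aq_a(X)\,f_{J_a^2v}
  +2\sum_{\gamma>0\text{ long}}\gamma(X)\,E_\gamma f_{K_\gamma v}.
$$
Here $q_1=\frac12(\beta-\alpha_1)$ and $q_2=q_3=\frac12\beta$. So
\eqref{eq:radial} holds with
$$
  \Lambda(X)=\frac{m+2}2\,\beta(X)+\frac{\alpha_1(X)}{2m}\,J_1^2 ,
$$
and the eigenvalues of $J_1^2$ on $V_m$ are the numbers $-j^2$.
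\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:casimir}]
Let $X_l$ be a real orthonormal basis of $\gp$, and let $A$ be the map
$X\otimes v\mapsto Xv$ on $\gp\otimes V_r\otimes E$. The operator
$\sum_lX_l^2$ is the difference of the Casimir elements of $\g$ and $\gk$.
It acts on $V_r\otimes E$ by $\kappa-C(E)-\frac12r(r+2)$, and on
$J_a\in\g$ by $(6d+12)-4$. Since $\ad J_a$ is skew on $\gp$,
$$
  \sum_lX_l\,[J_a,X_l]=\tfrac12\sum_l\big[X_l,[J_a,X_l]\big]=-(3d+4)J_a .
$$
For $v\in V_r\otimes E$ it follows that
$$
  \sum_lX_l\,AB(X_l\otimes v)
  =r\sum_lX_l^2v+(3d+4)\,r(r+2)\,v
  =r\big(\kappa-\kappa(r,E)\big)v .
$$
The submodule is lowest if and only if $AB=0$, which proves the first
claim. In the unitary case take the scalar product with $v$ and sum over
an orthonormal basis of $V_r\otimes E$. The left hand side becomes
$-\operatorname{tr}(A^*AB)$. As $B$ is a positive multiple of an
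orthogonal projection, this is at most $0$, with equality only for
$AB=0$.
\end{proof}

We return to the notation of section~\ref{sec:half}. The next proof uses
the method of successive Fourier expansions for small representations,
as in \cite{G-R-S 97} and \cite{Gi 19}. Its last step is an argument
used for $G_2$ in \cite[\S8]{G-G-S 02}.

\begin{proof}[Proof of Lemma~\ref{lem:detect}]
For $1\le l\le4$ grade $\g$ by giving $\alpha_1,\dots,\alpha_l$ the degree
$1$ and the other simple roots the degree $0$. Let $P_l=M_lN_l$ be the
corresponding parabolic subgroup. Then $N_1$ is the Heisenberg group with
centre $U_\beta$, one has $N_4=U$, and the quotients $N_{l+1}/N_l$ are
abelian. The characters of $N_l(\A)$ trivial on $N_l(\Q)$ correspond to
the rational elements $e$ of $\g_{-1}$.

We show by descending induction on $l$ that $\varphi_{N_l,\chi}=0$ for
every character $\chi$ which is nontrivial on $N_1(\A)$. Suppose that
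$\varphi_{N_l,\chi}\neq0$. By Lemma~\ref{lem:matumoto} and the remark
after Theorem~\ref{thm:singular}, the element $e$ lies in the minimal
orbit. The lines in this orbit form the flag variety $\bG/P_1$. By the
Bruhat decomposition $e$ is thus a rational multiple of
$\Ad(gn)E_{-\gamma}$, with $g\in M_l(\Q)$, $n\in N_l(\Q)$ and a long root
$\gamma$. Comparing the terms of lowest degree we see that $\gamma$ has
degree $1$ and that $n$ can be omitted. Hence
$\gamma=\alpha_i+\sum_{k>l}n_k\alpha_k$ with $i\le l$ and $n_k\ge0$. Using
the Weyl group of $M_l$ we may assume $\langle\gamma,\alpha_k\rangle\le0$
for $k>l$. Then
$\langle\gamma,\gamma\rangle\le\langle\gamma,\alpha_i\rangle$, which forces
$\gamma=\alpha_i$ since $\gamma$ is long. As $M_l$ normalizes $N_1$ and
$\chi$ is nontrivial on $N_1(\A)$, we have $i=1$. After a further
conjugation by $T(\Q)$ we find $\varphi_{N_l,\psi_1}\neq0$. For $l=4$ this
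contradicts the hypothesis. For $l<4$, Fourier expansion along
$N_{l+1}/N_l$ gives a nonzero coefficient for a character of
$N_{l+1}(\A)$ which agrees with $\psi_1$ on $N_l(\A)$. This contradicts
the induction hypothesis.

The case $l=1$ shows that $\varphi_{U_\beta}$ is left invariant under
$N_1(\A)$. For $a,b\in\Q$ let $\varphi^{a,b}$ be the coefficient of
$\varphi$ along the abelian group $U_{\alpha_1}U_\beta$ for the character
$x_{\alpha_1}(s)x_\beta(t)\mapsto\psi(as+bt)$. We have just seen that
$\varphi^{a,0}=0$ for $a\neq0$. The reflection in the root
$\beta-\alpha_1$ interchanges $\alpha_1$ and $\beta$, so that
$\varphi^{0,b}=0$ for $b\neq0$. Conjugation by $U_{\beta-\alpha_1}(\Q)$ then
gives $\varphi^{a,b}=0$ for all $a$ and all $b\neq0$. Thus $\varphi$ is
left invariant under $U_\beta(\R)$, and hence under its
$\bG(\Q)$-conjugates. These generate $G$, which contains the kernel of
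the covering. Being genuine, $\varphi$ is zero.
\end{proof}

The last proof rests on the familiar principle that the Fourier--Jacobi
coefficient of a minimal representation is a single Heisenberg
representation (cf.~\cite{G-R-S 97}, \cite{G-S 05}). We establish it in
the form of an identity of scalar products, which applies to all of
$\mathcal A$ at once.

\begin{proof}[Proof of Lemma~\ref{lem:parity}]
Write $\alpha=\alpha_1$ and $z=h_1(\epsilon_p)$. Let $N$ be the Heisenberg
group generated by the $U_\gamma$ with $\langle\gamma,\alpha\rangle\ge1$;
its centre is $U_\alpha$. The long roots orthogonal to $\alpha$ are
$\pm(e_2+e_3)$ and $\pm e_1\pm e_4$. They generate a group
$H\cong\SL_2^3$, which normalizes $N$ and centralizes $U_\alpha$. Since
$$
  \alpha+(e_2+e_3)+(e_1+e_4)+(e_1-e_4)=2\beta ,
$$
the element $z$ lies over $H(\Q_p)$.

We first exhibit a quadratic element of $\mathcal J$. The seven root
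vectors for $e_1$ and $e_1\pm e_k$ commute. They span the centre of the
nilradical of a parabolic subalgebra, and the Levi factor
$\mathfrak{so}(7)$ acts on their span by its standard representation. Let
$Q$ be the invariant, non-degenerate real quadratic form in these
vectors. It is a highest weight vector of weight $2e_1$ in $S^2\g$. It
vanishes on the minimal orbit, because the quadratic functions on this
orbit form an irreducible module of highest weight $2\beta$. So some
power $Q^n$ lies in $\gr\mathcal J$. Every monomial of length at most $2n$
and weight $2ne_1$ is a product of $2n$ of the seven commuting vectors.
Hence $Q^n$ itself lies in $\mathcal J$. But $Q$ is a symmetric operator
on the unitary module $\Pi_1$, and therefore $Q\in\mathcal J$.

If $\gamma$ is a root of $H$, the pair $(\alpha,\gamma)$ is conjugate to
$(e_1+e_2,e_1-e_2)$ under the Weyl group. We conclude that
\begin{equation}
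\label{eq:heat}
  E_\alpha E_\gamma\,\varphi=D_\gamma\,\varphi\qquad(\varphi\in\mathcal A),
\end{equation}
where $D_\gamma$ is a real quadratic form in commuting elements of the
Lie algebra of $N(\R)$.

Let $\mathcal L$ be the space of square integrable functions on
$N(\Q)\backslash N(\A)$ with central character $\psi$. For
$\varphi\in\mathcal A$ let $r(\varphi)\in\mathcal L$ be the restriction of
$\varphi_{U_\alpha,\psi}$ to $N(\A)$. The map $r$ is $N(\A)$-equivariant,
and $r(E_\alpha\varphi)=2\pi i\,r(\varphi)$. By \eqref{eq:heat},
$$
  r(E_\gamma\varphi)=\frac1{2\pi i}\,D_\gamma\,r(\varphi),
$$
and the operator on the right is skew-symmetric on smooth functions. For
$\varphi,\varphi'\in\mathcal A$ consider the function
$$
  h\mapsto\big(r(h\varphi),r(h\varphi')\big)_{\mathcal L}.
$$
It is well defined on $H(\A)$, since $\varphi$ and $\varphi'$ are both
genuine, and it is left invariant under $H(\Q)$. By what we have just
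seen, its derivatives at $h=1$ along the $E_\gamma$ vanish, for all
$\varphi$ and $\varphi'$. As $\mathcal A$ is stable under translation,
the function is left invariant under $H(\R)$. By strong approximation it
is constant. In particular,
$$
  \big(r(z\varphi),r(z\varphi')\big)_{\mathcal L}
  =\big(r(\varphi),r(\varphi')\big)_{\mathcal L}
  \qquad(\varphi,\varphi'\in\mathcal A).
$$

If $r=0$ there is nothing to prove. Otherwise $r(\mathcal A)$ is dense,
since the representation of $N(\A)$ on $\mathcal L$ is irreducible. So
there is a unitary operator $\Omega$ on $\mathcal L$ with
$\Omega\,r(\varphi)=r(z\varphi)$ for all $\varphi\in\mathcal A$. It
intertwines the action of $n\in N(\A)$ with that of $znz^{-1}$.

The roots $\gamma$ with $\langle\gamma,\alpha\rangle=1$ come in pairs
$\{\gamma,\alpha-\gamma\}$. As $\alpha$ is simple, exactly one root in each
pair is positive. Thus $N=YY'$, where $Y=N\cap U$ is a maximal abelian
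subgroup and $Y'$ is the abelian group generated by the negative root
subgroups in $N$. The map $\phi\mapsto\phi_{Y,\psi_1}$ identifies
$\mathcal L$ with the Schr\"odinger model $L^2(Y'(\A))$. Conjugation by $z$
preserves $Y(\A)$, the character $\psi_1$ and $Y'(\A)$. By Schur's lemma,
$\Omega$ is in this model a constant $c_p$ times the substitution
$y'\mapsto z^{-1}y'z$. The function corresponding to $r(\varphi)$ is
continuous, and its value at $1$ is $R(\varphi)=\varphi_{Y,\psi_1}(1)$.
Therefore
\begin{equation}
\label{eq:R}
  R(z\varphi)=c_p\,R(\varphi)\qquad(\varphi\in\mathcal A).
\end{equation}

It remains to pass from $Y$ to $U$. Let $\mathcal F$ be the set of
products $\prod_{\gamma>0}x_\gamma(t_\gamma)$, in order of increasing
height, with all $t_\gamma$ in $[0,1)\times\prod_\ell\Z_\ell$. Induction
along the central series shows that $y\mathcal F$ is a fundamental domain
for $U(\Q)\backslash U(\A)$ for every $y\in U(\A)$. Integrating over
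$y\in Y(\Q)\backslash Y(\A)$ we get
$$
  \varphi_{U,\psi_1}(1)=\int_{\mathcal F}R(u\varphi)\,\psi_1(u)^{-1}\,du .
$$
Conjugation by $z$ only changes the signs of the $p$-components of some
of the $t_\gamma$, and it fixes $t_\alpha$. So it preserves $\mathcal F$,
the measure and $\psi_1$. Replacing $\varphi$ by $z\varphi$ and using
\eqref{eq:R} we obtain
$\varphi_{U,\psi_1}(z)=c_p\,\varphi_{U,\psi_1}(1)$, as claimed.
\end{proof}

\end{document}
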